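\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Stationary measures need not be invariant]{Stationary measures on homogeneous spaces\\ need not be invariant}
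\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2011, Benoist and Quint showed that a Zariski dense random walk with
bounded steps on a finite-volume quotient of a simple Lie group has no
non-atomic stationary measure other than Haar measure. Eskin and
Lindenstrauss later replaced bounded steps by a finite first moment. We show
that the theorem is false without a moment hypothesis. Every countable
Zariski dense subgroup of a noncompact center-free simple Lie group carries a
symmetric random walk of finite entropy with continuum many non-invariant
ergodic stationary measures on a given finite-volume quotient. Each of them
makes the quotient into the Poisson boundary of the walk. We also construct
walks with singular stationary measures of full dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The space $\SL_2(\R)/\SL_2(\Z)$ of unimodular lattices in the plane is a good
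example to keep in mind. Choose matrices independently at random and apply
them one after another to a lattice. If the matrices do not lie in a proper
algebraic subgroup, one expects the resulting sequence of lattices either to
stay in a finite set or to spread out according to Haar measure. This is a
theorem when large matrices are sufficiently rare. We show that it fails in
general, even on compact quotients, where no mass can escape.

\subsection*{Stationary measures: stiffness}

Let a group $G$ act on a space $X$, and let $\mu$ be a probability measure on
$G$. A probability measure $\nu$ on $X$ is \emph{$\mu$--stationary} if
\begin{equation}\label{eq:stationary}
\nu=\mu*\nu=\int g\nu\,d\mu(g),
\end{equation}
and it is \emph{ergodic} if it is an extreme point among such measures.
Furstenberg \cite{Fur98} called the action \emph{$\mu$--stiff} if every
stationary measure is invariant under the group generated by $\supp\mu$. He
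proved that the action of $\SL_d(\Z)$ on the torus is stiff for certain special
$\mu$, and suggested that generating the group should be the only condition
needed.

Now let $G$ be a noncompact simple Lie group, let $\Lambda$ be a lattice, and
suppose that $\supp\mu$ generates a Zariski dense subgroup. Benoist and Quint
\cite{BQ11} proved that $G/\Lambda$ is $\mu$--stiff when $\mu$ has compact
support. They raised the problem of relaxing the moment hypotheses of their
theory in \cite[Question~2]{BQ12}. Eskin and Lindenstrauss \cite{EL}, for
stiffness, and B\'enard and de Saxc\'e \cite{BdS22}, for recurrence and
equidistribution, reduced these hypotheses to a finite first moment:
\begin{equation}\label{eq:moment}
\int\log\|\Ad g\|\,d\mu(g)<\infty .
\end{equation}
To our knowledge it has remained open whether stiffness needs any moment
hypothesis at all. That is the question settled here.

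\subsection*{Stationary measures: boundaries}

The opposite of an invariant measure is a boundary. Let $\mu$ be a
probability measure on a countable group $\Gamma$. We call it
\emph{non-degenerate} if its support generates $\Gamma$ as a semigroup. Let
$Z_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. A
stationary measure $\nu$ is a \emph{boundary measure} if $Z_n\nu$ converges
weakly to a point mass almost surely.

A function $h\colon\Gamma\to\R$ is \emph{harmonic} if
$h(\gamma)=\sum_g\mu(g)h(\gamma g)$. The pair $(X,\nu)$ is the \emph{Poisson
boundary} of $(\Gamma,\mu)$ if $\nu$ is a boundary measure and every bounded
harmonic function has the form
\begin{equation}\label{eq:poisson}
h(\gamma)=\int F(\gamma y)\,d\nu(y)
\end{equation}
for a bounded Borel function $F$ on $X$. The familiar boundaries are flag
varieties and similar spaces, which carry no invariant probability measure.

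\subsection*{The inverse problem}

Equation \eqref{eq:stationary} can also be read as an equation for $\mu$.
Eskin and Rafi \cite{ER26}, building on Connell and Muchnik \cite{CM07}, solve
it when $\nu$ is a regular measure in the Thurston class on the space of
projective measured foliations. Suitable translates $\gamma\nu$ are narrow
spikes. They subtract a positive sum of spikes from $\nu$ and repeat the
process on the remainder with narrower spikes. The coefficients form the
measure $\mu$.

We carry out such a subtraction on $G/\Lambda$. Haar measure is invariant, so
it produces no spikes, and there is no other obvious candidate for $\nu$. We
therefore build $\nu$ and $\mu$ together.

\subsection*{Main theorem}

Throughout, $G$ is a nontrivial connected semisimple Lie group with trivial
center and no compact factors, and $\Gamma<G$ is a countable Zariski dense
subgroup. It may be discrete or dense. Fix a non-degenerate probability
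measure $\mu_0$ on $\Gamma$ and a number $0<\epsilon<1$. An
\emph{$\epsilon$--perturbation} of $\mu_0$ is a measure
\begin{equation}\label{eq:perturbation}
\mu=(1-\epsilon)\mu_0+\epsilon\sigma,
\end{equation}
where $\sigma$ is a probability measure on $\Gamma$.

\begin{theorem}\label{thm:main}
Let $\Lambda<G$ be an irreducible lattice and let $X=G/\Lambda$. There are an
$\epsilon$--perturbation $\mu$ of $\mu_0$, with $\sigma$ symmetric, and a
$\mu$--stationary probability measure $\nu$ on $X$ such that $(X,\nu)$ is the
Poisson boundary of $(\Gamma,\mu)$. The measure $\nu$ is ergodic, non-atomic,
singular with respect to Haar measure, and not $\Gamma$--invariant. Moreover,
either one of the following can be arranged.
\begin{enumerate}[\rm(a)]
\item The measure $\sigma$ has finite entropy, and the same $\mu$ has
continuum many pairwise singular stationary measures with all of these
properties.
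\item We have $\nu(E)=0$ for every Borel set $E$ of Hausdorff dimension less
than $\dim X$.
\end{enumerate}
\end{theorem}

If $\mu_0$ is symmetric and has finite entropy, then the same is true of $\mu$
in part (a). For example, if $\Gamma$ is finitely generated, stiffness of the
simple random walk is destroyed by an arbitrarily small symmetric perturbation
of finite entropy.

The construction also solves the inverse problem up to weak approximation.
The only obstruction is that the first remainder must be nonnegative.

\begin{theorem}\label{thm:inverse}
For a probability measure $\lambda$ on $X=G/\Lambda$, the following are
equivalent.
\begin{enumerate}[\rm(i)]
\item $\lambda\ge(1-\epsilon)\,\mu_0*\lambda$.
\item $\lambda$ is a weak limit of measures, each of which is stationary for
some $\epsilon$--perturbation of $\mu_0$.
\item $\lambda$ is a weak limit of measures $\nu$ as in
Theorem~\ref{thm:main}{\rm(b)}.
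\end{enumerate}
Letting $\epsilon$ vary, every probability measure on $X$ is a weak limit of
measures that make $X$ the Poisson boundary of a symmetric non-degenerate
random walk on $\Gamma$.
\end{theorem}

\begin{remark}[Equidistribution]
Let $\mu$ and $\nu$ be as in Theorem~\ref{thm:main}. By the ergodic theorem,
for $\nu$--almost every $y$ the trajectory $g_n\cdots g_1y$ almost surely
equidistributes with respect to the non-invariant measure $\nu$. Thus the
equidistribution theorems of \cite{BQ13b,BdS22} also fail without a moment
hypothesis.
\end{remark}

\subsection*{Moment assumptions and regularity}

Under \eqref{eq:moment}, Haar measure is the only non-atomic stationary measure
in the setting of Theorem~\ref{thm:main}; see \cite{EL} and
\cite[Corollary~1.2]{PSS23}. Our walks therefore have infinite first moment.
The proof gives no upper bound on their tails, and we do not determine the
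weakest moment hypothesis that implies stiffness.

Part (b) cannot be improved to absolute continuity. Indeed, let $m$ be Haar
measure and suppose that $Fm$ is stationary. The minimum of two stationary
measures is stationary (see the proof of Lemma~\ref{lem:boundary}), so
$\min(F,c)$ is an average of its own translates for every $c>0$. Strict
convexity of $L^2(m)$ makes it $\Gamma$--invariant, and mixing makes it
constant. Hence $F=1$. Estimate \eqref{eq:frostman} below shows that we can
come within an arbitrarily slowly growing factor of the bound on balls that
would force absolute continuity.

\subsection*{Relation to translation surfaces}

Apart from the volume of small balls, the only property of $G/\Lambda$ that we
use is mixing. By a \emph{mixing $G$--space} we mean a locally compact second
countable Hausdorff space $X$ with more than one point, a continuous action of
$G$, and a mixing invariant probability measure $m$ of full support. By the
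Howe--Moore theorem \cite{HM79}, quotients by irreducible lattices are
examples, and for simple $G$ it is enough that $m$ be ergodic.

\begin{theorem}\label{thm:general}
Theorems~\ref{thm:main} and~\ref{thm:inverse} hold for every mixing $G$--space
$(X,m)$, with $m$ in place of Haar measure and with the assertion about
Hausdorff dimension omitted.
\end{theorem}

\begin{corollary}\label{cor:center}
Let $G'$ be a connected semisimple Lie group with finite center and no compact
factors, let $X$ be a mixing $G'$--space, and let $\Gamma'<G'$ be a countable
subgroup with Zariski dense adjoint image. There is a symmetric probability
measure of finite entropy with support $\Gamma'$ that has a non-atomic
stationary measure on $X$ which is not $\Gamma'$--invariant.
\end{corollary}

The corollary applies to $\SL_d(\Z)$ acting on $\SL_d(\R)/\SL_d(\Z)$. It also
applies to $\SL_2(\R)$ acting on a component of a stratum of unit-area
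translation surfaces, where the Masur--Veech measure is finite and ergodic
\cite{Mas82,Vee82}. The stiffness proved there by Eskin and Mirzakhani
\cite{EM18} for absolutely continuous walks therefore does not extend to all
Zariski dense walks.

\subsection*{Historical remarks and prior work}

Stiffness on tori was proved for large classes of walks by Bourgain, Furman,
Lindenstrauss and Mozes \cite{BFLM11} and by Benoist and Quint \cite{BQ11}.
General homogeneous spaces were treated in \cite{BQ13a,EL,PSS23}. All of these
results assume at least \eqref{eq:moment}. We make no claim about tori: the
linear action of $\SL_d(\Z)$ is not mixing, and our method does not apply to
it.

Choosing a step distribution inductively, with each level adapted to long
words in the earlier levels, goes back at least to Kaimanovich and Vershik
\cite{KV83}. Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV19} combined
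this with slowly decaying weights, for which a record level is eventually
never repeated before it is broken. They obtained nontrivial Poisson boundaries
for groups with infinite conjugacy classes. Erschler and Kaimanovich
\cite{EK23} identified such boundaries with boundaries of forests, using the
positions of the walk just before record times.

Section~\ref{sec:levels} borrows both of these ideas, and
Lemma~\ref{lem:divergent} is a geometric counterpart of the switching elements
in those papers. Their boundaries are built from the group, whereas ours must
lie in a given space with an invariant volume. The subtraction scheme comes
from \cite{ER26,CM07}, although we use none of their theorems. The word
``spike'' has their meaning, not that of \cite{EK23}. The products
\eqref{eq:riesz} are modeled on Riesz products.

\subsection*{Outline of the proof}

At stage $k$ we have chosen a part $\mu_{<k}$ of $\mu$, of mass $1-q_k$, and an
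absolutely continuous probability measure $\lambda_k$ satisfying
\begin{equation}\label{eq:remainder}
\lambda_k-\mu_{<k}*\lambda_k=q_kf_k\,m .
\end{equation}
The density $f_k$ is the normalized remainder. Solving \eqref{eq:remainder}
shows that $\lambda_k$ is an average of translates of $f_km$. A finite set
$W_k\subset\Gamma$ accounts for most of this average.

Write $f_k$ as a positive sum of narrow bumps. To subtract these from the
remainder, we need each bump to be close to a translate of $\lambda_k$. We
arrange this by multiplying $f_k$ by rapidly oscillating factors. Mixing of all
orders shows that the new density $f_{k+1}$ is weakly close to $f_k$. At the
same time, for each bump there is a single element of $\Gamma$ that carries all
the translates $wf_{k+1}$, $w\in W_k$, onto that bump. We add these elements to
the walk and subtract the fraction $1/(k+1)$ of the remainder. This step is
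the subject of Sections~\ref{sec:spikes} and~\ref{sec:sums}.

The sum of the fractions diverges, so the remainder tends to zero. The errors
come from words that use two new elements, and they are summable because the
sum of the squares of the fractions converges. In Section~\ref{sec:levels} we
use this to assign a point of $X$ to almost every sample path. Its law is the
required stationary measure. Section~\ref{sec:construction} carries out the
induction.

\subsection*{Order of choosing the constants}

The weights $q_k$ are fixed at the start. The dimension estimate depends on
making the choices at stage $k$ in the following order.
\begin{enumerate}
\item \emph{Words.} The set $W_k$ depends only on the earlier stages.
\item \emph{Bumps.} Their width depends on $W_k$. They determine a bound
$D_{k+1}$ for the next density.
\item \emph{Scale.} The radius $r_k$ is chosen small in terms of $D_{k+1}$.
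\item \emph{New elements.} These are chosen last, so large that the
modification of $f_k$ is negligible at scales above $r_k$. This does not
change $D_{k+1}$.
\end{enumerate}

\subsection*{Use of AI tools}

The arguments and the text of this paper were produced by an AI system.

\section{Preliminaries}\label{sec:prelims}

Here we fix notation and state the two results on semisimple groups that enter
the construction. We also record the standard consequences of being a boundary
measure.

From now on $(X,m)$ is a mixing $G$--space with a compatible metric $\dist$.
The measure $m$ has no atoms. Indeed, an atom would have a finite orbit, so it
would be fixed by the connected group $G$, and by mixing it would have full
measure.

\subsection*{Densities}

A \emph{density} is a continuous compactly supported function $f\ge0$ with
$\int f\,dm=1$. We identify $f$ with the measure $fm$. Since $m$ is invariant,
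the translate $\gamma f$ is the density $f\circ\gamma^{-1}$.

Weak convergence is tested against bounded continuous functions. On finite
positive measures it is metrized by the norm
\[
\|\lambda\|_*=\sup\bigl\{|\lambda(\psi)| : |\psi|\le1,\
\psi\text{ is $1$--Lipschitz}\bigr\}.
\]
Densities are weakly dense among probability measures because $m$ has full
support. For a finite positive measure $\alpha$ on $\Gamma$, the map
$\lambda\mapsto\alpha*\lambda$ is weakly continuous, by dominated convergence.

\subsection*{Mixing of all orders}

We call sequences $(g_{1,n}),\dots,(g_{r,n})$ in $G$ \emph{pairwise divergent}
if, for $i\ne j$, the sequence $g_{i,n}g_{j,n}^{-1}$ has no convergent
subsequence. Mozes proved that a mixing action of a connected semisimple Lie
group with finite center is mixing of all orders. For our space this reads as
follows.

\begin{theorem}[Mozes \cite{Moz92}]\label{thm:mozes}
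If $(g_{1,n}),\dots,(g_{r,n})$ are pairwise divergent and
$\psi_1,\dots,\psi_r\in L^\infty(m)$, then
\[
\lim_{n\to\infty}\int\prod_{i=1}^r\psi_i(g_{i,n}y)\,dm(y)
=\prod_{i=1}^r\int\psi_i\,dm .
\]
\end{theorem}

\subsection*{Loxodromic elements}

Let $P$ be a minimal parabolic subgroup of $G$. The action of $G$ on $G/P$ is
faithful, since its kernel is an amenable normal subgroup. The stabilizer of a
point of $G/P$ fixes no other point.

\begin{theorem}[Benoist--Labourie \cite{BL93}, Prasad \cite{Pra94}]
\label{thm:lox}
The group $\Gamma$ contains a loxodromic element $\gamma$. In particular, there
are distinct points $\xi^{+},\xi^{-}\in G/P$ and open dense sets
$O^{+},O^{-}\subset G/P$ such that $\gamma^{\pm n}\eta\to\xi^{\pm}$, uniformly
for $\eta$ in compact subsets of $O^{\pm}$.
\end{theorem}

\subsection*{Boundary measures}

\begin{lemma}\label{lem:boundary}
Let $\mu$ be non-degenerate, and let $\nu$ be a boundary measure on $X$ that is
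not a point mass. Then $\nu$ is ergodic, non-atomic and not
$\Gamma$--invariant. It is singular with respect to $m$ and with respect to
every other boundary measure for $\mu$.
\end{lemma}

\begin{proof}
Write $Z_n\nu\to\delta_x$. If $\nu$ were invariant it would equal $\delta_x$,
so it is not invariant.

Suppose that $\nu'$ is a stationary probability measure with $\nu'\le C\nu$.
Then $Z_n\nu'\to\delta_x$ as well. Taking expectations gives
$\nu'=\EE\,\delta_x=\nu$. This proves ergodicity.

If $\nu$ has atoms, those of maximal mass form a finite set, which is
$\Gamma$--invariant by \eqref{eq:stationary}. The uniform measure on this set
is stationary and bounded by a multiple of $\nu$. It therefore equals $\nu$,
which contradicts non-invariance.

Finally, let $\nu''$ be a stationary probability measure that is not singular
with respect to $\nu$. The measure $\mu*(\nu\wedge\nu'')$ is bounded by both
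$\nu$ and $\nu''$ and has the same mass as $\nu\wedge\nu''$. Thus
$\nu\wedge\nu''$ is stationary, and so it is a positive multiple of $\nu$. If
$\nu''$ is a boundary measure, symmetry gives $\nu''=\nu$. If $\nu''=m$, we get
$Z_n\nu\le Cm$ for all $n$, and hence $\delta_x\le Cm$. This is impossible.
\end{proof}

\section{Spikes}\label{sec:spikes}

In this section we modify a density, by a weakly small amount, so that finitely
many of its translates take prescribed shapes. The first lemma supplies the
group elements. We treat them together with their inverses in order to obtain
symmetric walks, and we use $s,t\in\{+,-\}$ for signs.

\begin{lemma}\label{lem:divergent}
Let $W\subset\Gamma$ be finite and let $J\ge1$. There are
$\gamma_1,\dots,\gamma_J\in\Gamma$ such that the constant sequence $e$ and the
$2J|W|$ sequences
\[
(\gamma_i^{sn}w)_{n\ge1},\qquad 1\le i\le J,\quad s=\pm,\quad w\in W,
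\]
are pairwise divergent.
\end{lemma}

\begin{proof}
Take $\gamma$, $\xi^\pm$ and $O^\pm$ from Theorem~\ref{thm:lox}. We first find
$(h_1,\dots,h_J)\in\Gamma^J$ such that the points $w^{-1}h_i\xi^s$ are pairwise
distinct. For $(i,s,w)\ne(j,t,v)$, the equation
\begin{equation}\label{eq:coincidence}
w^{-1}h_i\xi^s=v^{-1}h_j\xi^t
\end{equation}
defines a Zariski closed subset of $G^J$. We check that this subset is proper.
\begin{itemize}
\item If $i\ne j$, this follows from transitivity of $G$ on $G/P$.
\item If $i=j$ and $s=t$, then $v\ne w$. If \eqref{eq:coincidence} held
identically, $vw^{-1}$ would act trivially on $G/P$.
\item If $i=j$ and $s\ne t$, and \eqref{eq:coincidence} held identically, then
replacing $h_i$ by $h_ip$ would show that every $p$ fixing $\xi^s$ also fixes
$\xi^t$.
\end{itemize}
Since $G^J$ is Zariski irreducible and $\Gamma^J$ is Zariski dense, some point
of $\Gamma^J$ avoids these finitely many subsets. Put
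$\gamma_i=h_i\gamma h_i^{-1}$.

Each sequence $\gamma_i^{sn}w$ leaves every compact set, since $\gamma_i$ is
loxodromic. Suppose that
\[
k_n=(\gamma_i^{sn}w)(\gamma_j^{tn}v)^{-1}
\]
converges to $k$ along a subsequence. Choose
$\eta\in h_jO^{-t}\cap k^{-1}h_iO^{-s}$, and pass to the limit in the identity
\[
v^{-1}\gamma_j^{-tn}\eta=w^{-1}\gamma_i^{-sn}k_n\eta .
\]
This gives $v^{-1}h_j\xi^{-t}=w^{-1}h_i\xi^{-s}$, so $(i,s,w)=(j,t,v)$.
\end{proof}

\begin{lemma}\label{lem:spikes}
Let $W$, $J$ and $\gamma_1,\dots,\gamma_J$ be as in Lemma~\ref{lem:divergent}.
Let $f$ and $\varphi_{i,w}$, for $1\le i\le J$ and $w\in W$, be densities. For
all large $n$ there is $c_n>0$ such that
\begin{equation}\label{eq:riesz}
f^{(n)}(y)=c_n\,f(y)\prod_{i=1}^J\prod_{s=\pm}\prod_{w\in W}
\varphi_{i,w}(\gamma_i^{sn}wy)
\end{equation}
is a density. We have $c_n\to1$, and for all $i,s,w$,
\begin{align}
\supp f^{(n)}&\subset\supp f, &
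\gamma_i^{sn}w\,\supp f^{(n)}&\subset\supp\varphi_{i,w},\label{eq:supports}\\
f^{(n)}&\to f\ \text{weakly}, &
\gamma_i^{sn}w\,f^{(n)}&\to\varphi_{i,w}\ \text{weakly}.\label{eq:limits}
\end{align}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:mozes}, the integral of the right side of
\eqref{eq:riesz}, without $c_n$, tends to $1$. Hence $c_n$ exists for large $n$
and tends to $1$. The inclusions \eqref{eq:supports} follow from the formula.

Let $\psi$ be bounded and continuous. Applying Theorem~\ref{thm:mozes} with
$\psi f$ in place of $f$ gives the first limit in \eqref{eq:limits}. Applying
it with $\psi\varphi_{i,w}$ in place of the single factor indexed by $(i,s,w)$
gives
\[
\int\psi(\gamma_i^{sn}wy)\,f^{(n)}(y)\,dm(y)\longrightarrow
\int\psi\,\varphi_{i,w}\,dm,
\]
which is the second limit.
\end{proof}

To identify the Poisson boundary, we will need to recover a word $w$ from a
point of $wL$. Call a set $L\subset X$ \emph{$W$--separated} if the sets $wL$,
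$w\in W$, are pairwise disjoint.

\begin{lemma}\label{lem:separated}
For every nonempty finite $W\subset\Gamma$ there is a constant $M$ with the
following property. Every density $f$ is a weak limit of densities $f^\flat$
such that $\|f^\flat\|_\infty\le M\|f\|_\infty$ and $\supp f^\flat$ is a
$W$--separated subset of $\supp f$.
\end{lemma}

\begin{proof}
Fix densities $\varphi$ and $\varphi'$ with disjoint supports. Apply
Lemma~\ref{lem:spikes} to the set $W^{-1}W$, with $J=1$,
$\varphi_{1,e}=\varphi$, and $\varphi_{1,h}=\varphi'$ for $h\ne e$. Once
$c_n\le2$, the densities $f^{(n)}$ satisfy the required bound with
\[
M=2\max\bigl(\|\varphi\|_\infty,\|\varphi'\|_\infty\bigr)^{2|W^{-1}W|}.
\]
Suppose that $wy=vz$, where $y,z\in\supp f^{(n)}$ and $w,v\in W$ are distinct.
Then $z=hy$ with $h=v^{-1}w\ne e$. By \eqref{eq:supports}, the point
$\gamma_1^nz=\gamma_1^nhy$ lies in both $\supp\varphi$ and $\supp\varphi'$, a
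contradiction.
\end{proof}

\section{Approximating the remainder by spikes}\label{sec:sums}

We now prove two versions of the inductive step. The first uses a single spike
and will give finite entropy. The second approximates the whole remainder by a
positive sum of spikes and will give full dimension. Both produce the following
configuration.

\begin{definition}\label{def:refinement}
Let $W\subset\Gamma$ be finite and nonempty, let $\delta>0$, and let
$K\subset X$ be compact. A \emph{$(W,\delta)$--refinement} of $K$ consists of a
finite set $A\subset\Gamma$ and a nonempty compact set $K'$ such that, for some
compact set $L\subset K$:
\begin{itemize}
\item[(R1)] $L$ is $W$--separated;
\item[(R2)] $K'\subset L$, and $awK'\subset L$ for $a\in A$ and $w\in W$;
\item[(R3)] $\diam(uawK')\le\delta$ for $a\in A$ and $u,w\in W$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:one}
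Fix $W$ and $\delta$, and let $(f_z)$ be a finite family of densities. There
are $a\in\Gamma$ and, for each $z$, two densities $f_{z0},f_{z1}$ with disjoint
supports, such that $(\{a,a^{-1}\},\supp f_{zb})$ is a
$(W,\delta)$--refinement of $\supp f_z$ for $b=0,1$.
\end{proposition}

\begin{proof}
For each $z$, take a density supported in a sufficiently small open subset of
$\{f_z>0\}$ and apply Lemma~\ref{lem:separated}. We obtain a density
$\varphi_z$ whose support $L_z\subset\supp f_z$ is $W$--separated and satisfies
$\diam(uL_z)\le\delta$ for $u\in W$. Since $m$ has no atoms, the open set
$\{\varphi_z>0\}$ contains the supports of two densities $\psi_{z0},\psi_{z1}$
with disjoint supports.

Take $\gamma_1$ from Lemma~\ref{lem:divergent} with $J=1$. For each pair
$(z,b)$, apply Lemma~\ref{lem:spikes} with $f=\psi_{zb}$ and with
$\varphi_{1,w}=\varphi_z$ for all $w$. Choose one $n$ that is large enough for
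all these pairs, and set $a=\gamma_1^n$ and $f_{zb}=\psi_{zb}^{(n)}$. The
inclusions \eqref{eq:supports} give the conclusion, with $L=L_z$.
\end{proof}

In the next statement it is important that $D$ does not depend on the accuracy
$\kappa$.

\begin{proposition}\label{prop:sum}
Fix $W$ and $\delta$, and let $f$ be a density. There is $D<\infty$ such that,
for every $\kappa>0$, there are a density $f'$ and a finitely supported
symmetric probability measure $\sigma'$ on $\Gamma$ with the following
properties.
\begin{enumerate}[\rm(a)]
\item $(\supp\sigma',\supp f')$ is a $(W,\delta)$--refinement of $\supp f$.
\item $\|f'\|_\infty\le D$.
\item $\|f'-f\|_*<\kappa$, and $\|\sigma'*(wf')-f\|_*<\kappa$ for every
$w\in W$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose continuous functions $\chi_1,\dots,\chi_J\colon X\to[0,1]$ whose sum is
$1$ on $\supp f$ and which satisfy $\diam(u\supp\chi_i)\le\delta$ for $u\in W$.
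If $\int\chi_if\,dm=0$, then $\chi_i$ vanishes on $\supp f$ and we discard it.
With $M$ as in Lemma~\ref{lem:separated}, put
\[
c=\frac12\min_i\int\chi_if\,dm>0,\qquad
D=2M\|f\|_\infty\left(\frac{M\|f\|_\infty}{c}\right)^{2J|W|}.
\]

Now let $\kappa>0$. Choose $f^\flat$ from Lemma~\ref{lem:separated} so close to
$f$ that $\|f^\flat-f\|_*<\kappa/2$ and
\[
\pi_i:=\int\chi_if^\flat\,dm\ge c\qquad(1\le i\le J).
\]
The densities $\varphi_i=\chi_if^\flat/\pi_i$ are bounded by $M\|f\|_\infty/c$,
and
\begin{equation}\label{eq:decomposition}
f^\flat=\sum_{i=1}^J\pi_i\varphi_i,\qquad\sum_{i=1}^J\pi_i=1 .
\end{equation}

Apply Lemma~\ref{lem:spikes} to $f^\flat$, with $\varphi_{i,w}=\varphi_i$ for
all $w$, and set
\[
f'=(f^\flat)^{(n)},\qquad
\sigma'=\sum_{i=1}^J\frac{\pi_i}2
\bigl(\delta_{\gamma_i^n}+\delta_{\gamma_i^{-n}}\bigr).
\]
Part (a) holds with $L=\supp f^\flat$, by \eqref{eq:supports} and the inclusion
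$\supp\varphi_i\subset L\cap\supp\chi_i$. Part (b) holds once $c_n\le2$. By
\eqref{eq:limits} and \eqref{eq:decomposition}, both $f'$ and $\sigma'*(wf')$
converge weakly to $f^\flat$ as $n\to\infty$. Thus (c) holds for large $n$.
\end{proof}

\section{Good levels}\label{sec:levels}

In this section we show that a suitable sequence of refinements produces a
Poisson boundary inside $X$. We assign a level to each step of the walk and
look at the walk just before it first reaches a given level. At good levels,
property (R2) gives nested compact sets, and almost surely all sufficiently
high levels are good.

Fix an integer $N\ge1$. The levels are $0$ and the integers $k\ge N$. Put
$p_0=1-\epsilon$ and $\sigma_0=\mu_0$, and for $k\ge N$ put
\[
q_k=\frac{\epsilon N}{k},\qquad p_k=q_k-q_{k+1}=\frac{q_k}{k+1}.
\]
Given finitely supported symmetric probability measures $\sigma_k$, $k\ge N$,
define
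\begin{equation}\label{eq:mu}
\sigma=\sum_{k\ge N}\frac{N}{k(k+1)}\,\sigma_k,\qquad
\mu=(1-\epsilon)\mu_0+\epsilon\sigma=p_0\sigma_0+\sum_{k\ge N}p_k\sigma_k .
\end{equation}
Then $\sigma$ is a symmetric probability measure and $\mu$ is non-degenerate.
For $k\ge N$, let
\[
\mu_{<k}=p_0\sigma_0+\sum_{N\le j<k}p_j\sigma_j,\qquad
\theta_k=q_k\sum_{n\ge0}\mu_{<k}^{*n}.
\]
Since $\mu_{<k}$ has mass $1-q_k$, the measure $\theta_k$ is a probability
measure. It depends only on the $\sigma_j$ with $j<k$. The solution of
\eqref{eq:remainder} is $\lambda_k=\theta_k*f_k$.

\begin{definition}\label{def:admissible}
A sequence $(\sigma_k,W_k,K_k)_{k\ge N}$ is \emph{admissible} if, for every
$k\ge N$, the set $W_k\subset\Gamma$ is finite and satisfies
\begin{equation}\label{eq:W}
|W_k|\ge2,\qquad\theta_k(W_k)\ge1-k^{-2},
\end{equation}
and $(\supp\sigma_k,K_{k+1})$ is a $(W_k,1/k)$--refinement of $K_k$. We write
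$L_k$ for the corresponding set in Definition~\ref{def:refinement}.
\end{definition}

Fix an admissible sequence. Let $\omega=(\ell_n,g_n)_{n\ge1}$ be a sequence of
independent pairs with
\[
\PP(\ell_n=k,\ g_n=\gamma)=p_k\sigma_k(\gamma).
\]
Each $g_n$ has law $\mu$, and we call $\ell_n$ its level. Let $\cF_n$ be
generated by the first $n$ pairs, and let $Z_n=g_1\cdots g_n$, with $Z_0=e$.
For $k\ge N$, define
\[
\tau_k=\min\{n:\ell_n\ge k\},\qquad u_k=Z_{\tau_k-1},\qquad
s_k=u_k^{-1}u_{k+1}.
\]
Almost surely, the times $\tau_k$ are finite and tend to infinity. Summing over
the values of $\tau_k$ shows that $u_k$ has law $\theta_k$.

Level $k$ is \emph{good} in either of the following cases.
\begin{enumerate}[(1)]
\item No step of level $k$ occurs before $\tau_{k+1}$. Then
$\tau_k=\tau_{k+1}$ and $s_k=e$.
\item Exactly one step of level $k$ occurs before $\tau_{k+1}$, and the product
$w$ of the steps strictly between $\tau_k$ and $\tau_{k+1}$ lies in $W_k$. Then
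$s_k=aw$ with $a=g_{\tau_k}\in\supp\sigma_k$.
\end{enumerate}
Let $E_i$ be the event that all levels $k\ge i$ are good. Define
\begin{equation}\label{eq:beta}
\beta_k=\frac{k}{k+1}\,\delta_e
+\frac{k}{(k+1)^2}\sum_{w\in W_k}\theta_k(w)\,\sigma_k*\delta_w,
\qquad b_k=\beta_k(\Gamma),
\end{equation}
and, for $N\le i\le k$,
\[
\alpha_{i,k}=\theta_i*\beta_i*\cdots*\beta_{k-1},\qquad\text{so that}\quad
\alpha_{i,i}=\theta_i .
\]

\begin{lemma}\label{lem:good}
For $N\le i\le k$ and $\gamma\in\Gamma$,
\[
\PP\bigl(u_k=\gamma\text{ and levels }i,\dots,k-1\text{ are good}\bigr)
=\alpha_{i,k}(\gamma).
\]
Moreover, $0\le1-b_k\le\frac1{k(k+1)}$ and $\PP(E_i)\ge1-1/i$.
\end{lemma}

\begin{proof}
Let $\tau_k'$ be the second time at which the level is at least $k$. Four
objects are independent: the block of pairs before $\tau_k$, the pair at
$\tau_k$, the block strictly between $\tau_k$ and $\tau_k'$, and the pair at
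$\tau_k'$. The product of the steps in either block has law $\theta_k$. Each of
the two pairs has level $k$ with probability $p_k/q_k=1/(k+1)$.

Case (1) occurs when $\ell_{\tau_k}>k$. Case (2) occurs when
$\ell_{\tau_k}=k$, $\ell_{\tau_k'}>k$, and the product of the second block lies
in $W_k$. Thus the event that level $k$ is good and $s_k=\gamma$ has
probability $\beta_k(\gamma)$, and it is independent of the first block. That
block determines $u_k$ and the goodness of all levels below $k$. Since
$u_{k+1}=u_ks_k$, the first assertion follows by induction on $k$.

By \eqref{eq:beta} and \eqref{eq:W},
\[
1-b_k=\frac{1+k\bigl(1-\theta_k(W_k)\bigr)}{(k+1)^2}\le\frac1{k(k+1)} .
\]
Level $k$ is good with probability $b_k$, so summing over $k\ge i$ proves the
last assertion.
\end{proof}

\begin{proposition}\label{prop:boundary}
Almost surely, the compact sets $u_kK_k$ are eventually nested and shrink to a
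point $x=x(\omega)$. The law $\nu$ of $x$ is $\mu$--stationary and is not a
point mass. We have $Z_n\nu\to\delta_x$ almost surely, and $(X,\nu)$ is the
Poisson boundary of $(\Gamma,\mu)$.
\end{proposition}

\begin{proof}
\emph{Convergence.}
By Lemma~\ref{lem:good}, almost surely all large levels are good. By
\eqref{eq:W} and the Borel--Cantelli lemma, also $u_k\in W_k$ for all large
$k$. At a good level, (R2) gives
\begin{equation}\label{eq:nested}
u_{k+1}K_{k+1}=u_ks_kK_{k+1}\subset u_kL_k\subset u_kK_k .
\end{equation}
Since $\tau_k\to\infty$, case (2) occurs infinitely often. At large levels of
this kind, (R3) gives $\diam(u_{k+1}K_{k+1})\le1/k$. Hence the sets shrink to a
point. For any fixed points $y_k\in K_k$ we have $x=\lim_ku_ky_k$, so $x$ is
measurable.

\emph{Stationarity.}
Let $T$ be the shift on sequences. For $k>\ell_1$ we have
$u_k(\omega)=g_1u_k(T\omega)$. Passing to the limit gives
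\[
x(\omega)=g_1\,x(T\omega)\qquad\text{almost surely.}
\]
The point $x(T\omega)$ has law $\nu$ and is independent of $g_1$. Therefore
$\nu=\mu*\nu$.

Iterating gives $x(\omega)=Z_nx(T^n\omega)$, so for every bounded Borel
function $F$,
\begin{equation}\label{eq:conditional}
\EE\bigl(F(x)\mid\cF_n\bigr)=\int F(Z_ny)\,d\nu(y).
\end{equation}
Apply the martingale convergence theorem to a countable dense set of continuous
compactly supported functions $F$. It follows that $Z_n\nu\to\delta_x$ almost
surely.

\emph{Nontriviality.}
Suppose that $\nu=\delta_y$. Stationarity implies that $\Gamma$ fixes $y$. By
\eqref{eq:nested}, $y\in u_kL_k$ for large $k$, and so $y\in L_k$. This
contradicts (R1), since $|W_k|\ge2$.

\emph{Harmonic functions.}
Define a Borel map $\iota_k\colon X\to\Gamma$ by setting $\iota_k=w$ on $wL_k$,
for $w\in W_k$, and $\iota_k=e$ elsewhere. It is well defined by (R1). For all
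large $k$ we have $u_k\in W_k$ and $x\in u_kL_k$, and hence $\iota_k(x)=u_k$.

Let $h$ be a bounded harmonic function, and put $F=\limsup_kh\circ\iota_k$. The
bounded martingale $h(Z_n)$ converges almost surely. Evaluating it at the times
$\tau_k-1$ shows that its limit is
\[
\lim_kh(u_k)=F(x).
\]
By \eqref{eq:conditional}, $h(Z_n)=\int F(Z_ny)\,d\nu(y)$ almost surely. Every
element of $\Gamma$ equals some $Z_n$ with positive probability, so
\eqref{eq:poisson} holds.
\end{proof}

\section{Construction of the measures $\mu$ and $\nu$}\label{sec:construction}

By Proposition~\ref{prop:boundary} and Lemma~\ref{lem:boundary}, every
admissible sequence gives a pair $(\mu,\nu)$ with the properties listed before
(a) and (b) in Theorem~\ref{thm:main}. It remains to construct such sequences.
All arguments below, except the estimate for balls, apply to any mixing
$G$--space, so they also prove Theorem~\ref{thm:general}.

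\subsection*{Finite entropy}

\begin{proof}[Proof of Theorem~\ref{thm:main} with property {\rm(a)}]
Take $N=1$, and start with any density $f_\varnothing$. At stage $k$, suppose
that we have chosen $\sigma_j$ for $j<k$, and densities $f_z$ with pairwise
disjoint supports, indexed by the binary words $z$ of length $k-1$. Then
$\theta_k$ is determined. Choose $W_k$ satisfying \eqref{eq:W}, and apply
Proposition~\ref{prop:one} with $W=W_k$ and $\delta=1/k$. It gives an element
$a_k$ and densities indexed by the words of length $k$, again with pairwise
disjoint supports. Put
\[
\sigma_k=\tfrac12\bigl(\delta_{a_k}+\delta_{a_k^{-1}}\bigr).
\]
The entropy of the resulting measure $\sigma$ in \eqref{eq:mu} is at most
\[
\sum_{k\ge1}\frac{\log\bigl(2k(k+1)\bigr)}{k(k+1)}<\infty .
\]

For an infinite binary word $\zeta$, let $K_k^\zeta=\supp f_z$, where $z$
consists of the first $k-1$ letters of $\zeta$. The sequence
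$(\sigma_k,W_k,K_k^\zeta)$ is admissible, and $\mu$ does not depend on $\zeta$.
Let $x^\zeta$ and $\nu^\zeta$ be given by Proposition~\ref{prop:boundary}.

If $\zeta\ne\zeta'$, then $u_kK_k^\zeta$ and $u_kK_k^{\zeta'}$ are disjoint for
large $k$, so $x^\zeta\ne x^{\zeta'}$ almost surely. Since
$Z_n\nu^\zeta\to\delta_{x^\zeta}$, it follows that
$\nu^\zeta\ne\nu^{\zeta'}$. These measures are mutually singular by
Lemma~\ref{lem:boundary}.
\end{proof}

\subsection*{Full dimension}

When $X=G/\Lambda$, let $d=\dim X$ and use the metric induced by a
right-invariant Riemannian metric on $G$. Balls in $X$ are images of balls in
$G$, so there is $C_0$ such that
\begin{equation}\label{eq:volume}
m\bigl(B(y,2r)\bigr)\le C_0r^d\qquad(y\in X,\ 0<r\le1).
\end{equation}
For a general mixing $G$--space, put $d=0$.

Fix a nonincreasing function $\Phi\colon(0,1]\to[1,\infty)$ that tends to
infinity at $0$. Let $N\ge1$ and the initial density $f_N$ be arbitrary, and
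put $r_{N-1}=1/N$.

At stage $k\ge N$, suppose that $f_k$ and all data with smaller index have been
chosen. They determine $\theta_k$ and the measures $\alpha_{i,k}$ for
$N\le i\le k$. Choose $W_k$ satisfying \eqref{eq:W}. This determines $b_k$. Let
$D_{k+1}$ be the constant of Proposition~\ref{prop:sum} for $f=f_k$, $W=W_k$
and $\delta=1/k$. Next choose $r_k$ with
\begin{equation}\label{eq:radius}
0<r_k\le r_{k-1}/2,\qquad\Phi(r_k)\ge D_{k+1}.
\end{equation}

Finally, take $(f_{k+1},\sigma_k)=(f',\sigma')$ from
Proposition~\ref{prop:sum}. By part (c) of that proposition and
\eqref{eq:beta},
\[
\|\beta_k*f_{k+1}-b_kf_k\|_*\le\kappa .
\]
Convolution with each of the finitely many measures $\alpha_{i,k}$ is weakly
continuous. We may therefore choose $\kappa$ so small that
\begin{equation}\label{eq:step}
\bigl\|\alpha_{i,k+1}*f_{k+1}-b_k\,\alpha_{i,k}*f_k\bigr\|_*\le r_k^{d+1}
\qquad(N\le i\le k).
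\end{equation}
This completes the induction. With $K_k=\supp f_k$, we obtain an admissible
sequence. Let $x$ and $\nu$ be given by Proposition~\ref{prop:boundary}.

For $i\ge N$, define a measure $\nu_i$ by
$\nu_i(\psi)=\EE\bigl(\mathbf 1_{E_i}\psi(x)\bigr)$. These measures increase
to $\nu$, and $\nu-\nu_i$ has mass at most $1/i$. By Lemma~\ref{lem:good}, for
bounded continuous $\psi$,
\[
(\alpha_{i,k}*f_k)(\psi)=\EE\left(\mathbf 1_{\{i,\dots,k-1\text{ good}\}}
\int\psi(u_ky)f_k(y)\,dm(y)\right).
\]
Since $u_kK_k$ shrinks to $x$, dominated convergence gives
\begin{equation}\label{eq:converge}
\alpha_{i,k}*f_k\longrightarrow\nu_i\quad\text{weakly as }k\to\infty .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main} with property {\rm(b)}]
Fix $i\ge N$, $y\in X$ and $0<r\le r_i$. Choose $k>i$ with $r_k<r\le r_{k-1}$.
The function
\[
\psi(z)=\min\bigl\{r,\ \max\{0,\,2r-\dist(y,z)\}\bigr\}
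\]
is $1$--Lipschitz, takes values in $[0,r]$, equals $r$ on $B(y,r)$, and
vanishes outside $B(y,2r)$. Apply \eqref{eq:step} successively at the indices
$j\ge k$. Using $b_j\le1$, $\psi\ge0$ and \eqref{eq:converge}, we obtain
\[
r\,\nu_i\bigl(B(y,r)\bigr)\le\nu_i(\psi)
\le(\alpha_{i,k}*f_k)(\psi)+\sum_{j\ge k}r_j^{d+1}.
\]
The last sum is at most $2r^{d+1}$.

Since $m$ is invariant and $\alpha_{i,k}$ has mass at most $1$, we have
$\alpha_{i,k}*f_k\le D_km$. Also $D_k\le\Phi(r_{k-1})\le\Phi(r)$ by
\eqref{eq:radius}. Together with \eqref{eq:volume}, this gives
\begin{equation}\label{eq:frostman}
\nu_i\bigl(B(y,r)\bigr)\le(C_0+2)\,r^d\,\Phi(r)
\qquad(y\in X,\ 0<r\le r_i).
\end{equation}

Take $\Phi(r)=1+\log(1/r)$. For every $d'<d$, the right side of
\eqref{eq:frostman} is $O(r^{d'})$. Hence $\nu_i$ vanishes on Borel sets of
zero $d'$--dimensional Hausdorff measure. Letting $i\to\infty$ proves the same
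for $\nu$.
\end{proof}

\subsection*{Prescribing the stationary measure}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Clearly (iii) implies (ii). A measure that is stationary for
\eqref{eq:perturbation} satisfies the inequality in (i), and this inequality
passes to weak limits. Thus (ii) implies (i).

Assume (i), and write $\lambda=(1-\epsilon)\mu_0*\lambda+\epsilon\lambda'$,
where $\lambda'$ is a probability measure. Iteration gives
\[
\lambda=\theta*\lambda',\qquad
\theta=\epsilon\sum_{n\ge0}(1-\epsilon)^n\mu_0^{*n}.
\]
For every choice of $N$ we have $\theta_N=\theta$. Choose a density $f$ such
that $\theta*f$ is as close to $\lambda$ as desired, and run the preceding
construction with $f_N=f$. By \eqref{eq:step}, \eqref{eq:converge} and
Lemma~\ref{lem:good},
\[
\|\nu-\theta*f\|_*\le\|\nu-\nu_N\|_*
+\sum_{k\ge N}\bigl(r_k^{d+1}+1-b_k\bigr)\le\frac3N .
\]
Taking $N$ large proves (iii).

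For the last assertion, take $\mu_0$ symmetric and let $\lambda'$ be any
probability measure. The measure $\theta*\lambda'$ satisfies (i), and
$\|\theta*\lambda'-\lambda'\|_*\le2(1-\epsilon)$. Now let $\epsilon\to1$.
\end{proof}

\subsection*{Finite center}

\begin{proof}[Proof of Corollary~\ref{cor:center}]
Let $C$ be the center of $G'$, let $G=G'/C$, and let $\Gamma$ be the image of
$\Gamma'$ in $G$. The invariant measure on $X$ has no atoms, so $X/C$ has more
than one point and is a mixing $G$--space. Choose $\mu_0$ symmetric, of finite
entropy, and with support $\Gamma$. Let $\mu$ and $\nu$ be given on $\Gamma$
and $X/C$ by Theorem~\ref{thm:general}, with property (a).

Lift $\mu$ to a measure $\mu'$ on $\Gamma'$ by distributing the mass of each
element equally over its finite fiber. Then $\mu'$ is symmetric, has finite
entropy, and has support $\Gamma'$. Let $\nu'$ be the unique $C$--invariant
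lift of $\nu$ to $X$. The measure $\mu'*\nu'$ is $C$--invariant and projects to
$\mu*\nu=\nu$, so it equals $\nu'$. Since $\nu$ is non-atomic and not
invariant, the same is true of $\nu'$.
\end{proof}

\end{document}
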